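\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{pf}{\noindent{\it Proof:}\/ }{\qed\par\medskip}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}_{2}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[Curves with Good Reduction Everywhere]
{On the Number of Curves with Good Reduction Everywhere}
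\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Good reduction, Golod-Shafarevich groups, arithmetic surfaces,
Faltings height}
\subjclass[2020]{11G30, 14G40, 14H30, 20E18}

\begin{abstract}
We study how the number of curves with good reduction everywhere over a
fixed number field grows with the genus. We construct a family of smooth
curves whose base has points in every characteristic and which carries a
Golod-Shafarevich tower of \'etale covers. Using Rumely's local-global
principle we deduce that over a suitable field the number of such curves,
even of those with Faltings height linear in the genus, has no
quasi-polynomial bound.
\end{abstract}
\maketitle

In \cite{KP} and \cite{Ch} Keller and Pagano, and independently Chenal,
have constructed regular proper arithmetic surfaces over $\ZZ$ with an
infinite tower of geometrically connected finite \'etale covers. They start
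from a hyperelliptic curve with few bad primes compared to its genus and
apply the Golod-Shafarevich inequality. Their surfaces have singular
fibers, as they must: by Fontaine \cite{Fo} and Abrashkin \cite{Ab} no curve
of positive genus over $\QQ$ has good reduction everywhere. Singular fibers
can be avoided by working over a large number field, but the number of
relations then grows with the field. Keller and Pagano report that this
defeated their attempts in that direction \cite[Sect.~1.4]{KP}.

For a number field $K$ let $N_K(g)$ be the number of $\ov K$-isomorphism
classes of curves of genus $g$ over $K$ with good reduction at every finite
place. It is finite by Faltings \cite{Fa}. By Rumely \cite{Ru} every genus
occurs over some field, which depends on the genus. It is natural to ask how
$N_K(g)$ behaves when $K$ is fixed and $g$ grows. We have found no lower
bound in the literature, not even a field $K$ for which $N_K(g)\neq 0$
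infinitely often. Our result is the following.

\begin{theorem}
\label{main}
There are a number field $K$ and constants $\kappa,C>0$ with the following
property. For infinitely many $g$ there are at least
$$
\exp\bigl(\exp((\log g)^{\kappa})\bigr)
$$
curves of genus $g$ over $K$, pairwise nonisomorphic over $\ov K$, which have
good reduction at every finite place and Faltings height at most $Cg$.
\end{theorem}

In particular $N_K(g)$ is not $O(\exp((\log g)^A))$ for any $A$. The field
$K$ is not explicit, and we do not obtain curves of every large genus.

The idea is to build the tower over a function field and to choose the number
field afterwards, so that it contributes no relations. As in \cite{KP} and
\cite{Ch} we start from the covers that behave well at $2$ and force the
Galois action on them to be trivial. The use of infinitely many relations of
increasing depth goes back to Golod \cite{Go}; for towers of number fields
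see \cite{HMR}. In Section~1 we construct the group of the tower. In
Section~2 we spread the tower out, specialize it, and count.

\section{Covers of a family of marked elliptic curves}

Put $\zeta=e^{\pi i/3}$, $R=\ZZ[\zeta]$, and $F=\QQ(\zeta)$. Let $E/F$ be the
elliptic curve $y^2=x^3+1$, with origin $O$. It has complex multiplication
by $R$ and good reduction outside $6$, and $E[2]\subseteq E(F)$. Let $M=F(E)$
and let $u\in E(M)$ be the generic point.

Let $L$ be a large odd integer and let $H\subseteq\CC$ be the closed hexagon
with vertices $L\zeta^j$. Its long diagonals cut it into six triangles. Let
$\Sigma$ be the set of points of $R$ in the interiors of these triangles. It
is stable under $R^{\times}$, and it is the union of the
$k=(L-1)(L-2)$ triples
$$
\pm\{z,\;z-L,\;z-L\zeta\},\qquad z=x+y\zeta,\quad x,y\geq1,\quad x+y<L .
$$
These triples lie in $k$ distinct nonzero classes modulo $L$.

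Let $G$ be the maximal pro-$2$ quotient of
$\pi_1(E_{\ov M}\setminus\Sigma u,O)$. An {\em inertia element}\/ at
$\alpha\in\Sigma$ is a topological generator of an inertia subgroup of $G$
at $\alpha u$. The group $G$ is generated by two elements $a,b$ and by one
inertia element $x_\alpha$ for each $\alpha$. Since $O$ is rational,
$\Gal(\ov M/M)$ acts on $G$. Let $\Gamma\subseteq\Aut G$ be its image.
Generation and normal closure are always meant topologically.

The {\em depth}\/ $\omega(r)$ of an element $r$ of a free pro-$2$ group is
the largest $j$ such that $r-1$ lies in the $j$th power of the augmentation
ideal over $\FF$. We call a pro-$2$ group {\em Golod-Shafarevich}\/ if it has
a presentation with $d$ generators and a possibly infinite family of
relators $r$ such that
\begin{equation}
\label{gs}
1-d\tau+\sum_r\tau^{\omega(r)}<0\qquad\mbox{for some }0<\tau<1 .
\end{equation}
Relators of depth $1$ are allowed.

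\begin{theorem}
\label{group}
If $L$ is large enough, then $G$ has a quotient $\Pi$ with the following
properties.\\
{\rm 1.}\hspace*{1em}$\Pi$ is Golod-Shafarevich. It is generated by the images
of the inertia elements, and these have order at most $2$.\\
{\rm 2.}\hspace*{1em}There is a valuation $w$ of $\ov M$ above $2$, with
residue field transcendental over $\FF$, at which the cover of $E_{\ov M}$
attached to any finite quotient of $\Pi$ has good reduction.\\
{\rm 3.}\hspace*{1em}There is a finite extension $M'/M$, in which $F$ is
algebraically closed, such that the map $G\to\Pi$ is invariant under
$\Gal(\ov M/M')$.
\end{theorem}

The proof rests on two propositions. The first one uses the lifting of the
Klein four-group from characteristic $2$ with three branch points. Such
liftings were studied by Pagot \cite{Pa}; we give the equations we need.

\begin{proposition}
\label{two}
The group $G$ has a quotient $Q$ isomorphic to the free pro-$2$ product of
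$k$ copies of $(\ZZ/2)^2$ for which statement {\rm (2)} of Theorem
\ref{group} holds. The inertia elements have order $2$ in $Q$ and generate it.
\end{proposition}

\begin{pf}
Let $\Omega$ be the completed algebraic closure of $F(s)$ for the $2$-adic
Gauss valuation $w$, normalized by $w(2)=1$. Over $\Omega$ we use the smooth
model $y^2+y=x^3$ of $E$, with parameter $z=-x/y$ at $O$. Its reduction
$\ov E$ is supersingular. Let $u_0\in E(\Omega)$ have annihilator $LR$ and let
$u'$ be the point of the formal group with $z(u')=4s$. The point $u_0+u'$ is
transcendental over $F$, so we can embed $\ov M$ in $\Omega$ in such a way
that $u=u_0+u'$. This defines $w$ on $\ov M$. Since $L$ is odd, the $k$ triples
in $\Sigma u$ reduce to $k$ distinct points of $\ov E$.

Let $\{\alpha_0,\alpha_1,\alpha_2\}$ be a triple, ordered as above. For
$i=1,2$ the point $\delta_i=(\alpha_i-\alpha_0)u$ lies in the formal group.
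The numbers $z(\delta_i)/4$ are units whose ratio reduces to a primitive cube
root of unity. We have $[2](z)\in2z+z^3\ZZ[[z]]$, so by Hensel's lemma
$\delta_i=2\eta_i$, where $z(\eta_i)/2$ is a unit with the same reduction as
$z(\delta_i)/4$. As $x=z^{-2}+O(z)$, the numbers $c_i=-1/(4x(\eta_i))$ are
units with distinct reductions. Consider the double cover of $E$ given by
\begin{equation}
\label{as}
v^2+v=c_i\,x(P-\alpha_0u-\eta_i),\qquad P\in E .
\end{equation}
Here $(2v+1)^2=1-x(P-\alpha_0u-\eta_i)/x(\eta_i)$, so the cover is branched
exactly at $\alpha_0u$ and $\alpha_iu$. Let $X$ be the compositum of these
$2k$ covers. It has group $(\ZZ/2)^{2k}$, generated by inertia elements, and
$2g(X)-2=4^k\cdot 3k/2$.

For $c\neq0$ the Artin-Schreier cover $v^2+v=cx$ of $\ov E$ is ramified only
at $O$. Its conductor exponent is $2$, since $cz^{-2}$ is equivalent to
$c^{1/2}z^{-1}$. Apply this to $\bar c_1$, $\bar c_2$, and
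$\bar c_1+\bar c_2$. We see that the reductions of the equations (\ref{as})
define a connected cover $\ov X\to\ov E$ with group $(\ZZ/2)^{2k}$. It has $k$
branch points, each with inertia group $(\ZZ/2)^2$, and
$2g(\ov X)-2=4^k\cdot3k/2$ by the conductor-discriminant formula. The
normalization in $X$ of our model of $E$ therefore has an integral special
fiber whose geometric and arithmetic genera agree. So it is smooth, with
special fiber $\ov X$.

Let $Q$ be the Galois group over $\ov E$ of the maximal \'etale pro-$2$ cover
of $\ov X$. \'Etale covers of $\ov X$ lift uniquely to the smooth model of
$X$, compatibly with the action of $(\ZZ/2)^{2k}$. Hence $Q$ is a quotient of
$G$ in which the inertia elements have order $2$. The quotient of a smooth
curve over a discrete valuation ring by a finite group is smooth
\cite[Notes on Chapters 8 and 10]{KM}, so (2) holds for $Q$.

Choose in $Q$ an inertia group $(\ZZ/2)^2$ above each branch point in $\ov E$.
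As $\ov E$ has no \'etale double cover, these groups generate $Q$ modulo its
Frattini subgroup. So their free pro-$2$ product $Q'$ maps onto $Q$. The
kernel of $Q'\to(\ZZ/2)^{2k}$ is free pro-$2$ of rank $1+4^k(3k/4-1)$, and it
maps onto the pro-$2$ fundamental group of $\ov X$. The latter is free by
Shafarevich's theorem, and it has the same rank by the Deuring-Shafarevich
formula; see \cite{Cr}. Thus $Q'\cong Q$. In particular $(\ZZ/2)^{2k}$ is the
Frattini quotient of $Q$, so the inertia elements of $G$ generate $Q$.
\end{pf}

We next describe $\Gamma$. Let $A=\FF[[G]]$, with augmentation ideal $I$.
Give $g-1$ weight $2$ if $g$ is an inertia element and weight $1$ for any
other $g\in G$. Let $A_j$ be the closed span of the products
$(g_1-1)\cdots(g_r-1)$ of total weight at least $j$. These are
$\Gamma$-stable ideals, and
\begin{equation}
\label{compare}
I^j\subseteq A_j\subseteq I^{\lceil j/2\rceil}.
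\end{equation}
We write $\deg g\geq j$ if $g-1\in A_j$. We say that $\gamma\in\Gamma$ has
{\em level}\/ $\geq v$ if $(\gamma-1)A_j\subseteq A_{j+v}$ for all $j$. It is
enough to test this on $a-1$, $b-1$, and the $x_\alpha-1$, since the
monomials of weight at least $j$ in these elements already span $A_j$
topologically. If $\gamma$ has level $\geq v$, then
\begin{equation}
\label{raise}
\deg\bigl(\gamma(g)g^{-1}\bigr)\geq v+\deg g .
\end{equation}

Let $\fB$ be the set of ideals generated by a nonzero element of $R\cap 2H$.
Counting lattice points gives $\#\fB=2L^2+L$. A proper divisor of a nonzero
element of $R\cap 2H$ has absolute value at most $2L/\sqrt3$ and so lies in
$2H$. Thus $\fB$ is closed under taking divisors. For $\fb\in\fB$ let
$m(\fb)$ be the number of unordered pairs of distinct elements of $\Sigma$
that are congruent modulo $\fb$.

\begin{proposition}
\label{monodromy}
There is a constant $c$, independent of $L$, such that $\Gamma$ is a pro-$2$
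group generated by\\
{\rm a)}\hspace*{1em}at most $c$ elements of level $\geq1$;\\
{\rm b)}\hspace*{1em}one element $\lambda_\fb$ of level $\geq2$ for each
$\fb\in\fB$;\\
{\rm c)}\hspace*{1em}at most $c\cdot\#\fB$ elements of level $\geq3$.\\
The elements in {\rm b)} and {\rm c)} come from $\Gal(\ov M/M\ov F)$. If
$\fb\cap\Sigma=\emptyset$, then $\lambda_\fb$ acts trivially on $G$ modulo
the normal closure of at most $m(\fb)$ elements of degree $\geq4$.
\end{proposition}

\begin{pf}
Any inertia element at $\alpha$ has the form $gx_\alpha^eg^{-1}$ with
$e\in\ZZ_2^\times$, and so it is congruent to $x_\alpha$ modulo $A_3$. Thus the
class $\xi_\alpha\in\gr_2A$ of $x_\alpha-1$ is canonical. The elements in the
kernel of $G\to E[2]$ have degree $\geq2$, and $\Gamma$ acts trivially on
$E[2]$. Hence every element of $\Gamma$ has level $\geq1$. By (\ref{compare})
it follows that $\Gamma$ is a pro-$2$ group.

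Let $\cE$ be the smooth model of $E$ over $R[1/6]$ and let $Z\subseteq\cE$ be
the union of the $\cE[\fb]$ for $\fb\in\fB$. It is a horizontal divisor. Over
$\cE\setminus Z$ the sections $\alpha u$, for $\alpha\in\Sigma\cup\{0\}$, are
pairwise disjoint. By the specialization theorem for tame fundamental groups
\cite[Exp.~XIII]{SGA} the action on $G$ is unramified on $\cE\setminus Z$.
Choose a generator $\lambda$ of inertia in $\Gamma$ at each closed point of
$Z_F$. By purity, the quotient of $\Gamma$ by the normal closure of these
elements is a quotient of $\pi_1(\cE)$. Therefore the pro-$2$ group $\Gamma$ is
generated by the $\lambda$'s and at most $\dim H^1(\cE,\FF)$ other elements.
This dimension is finite and independent of $L$, which gives a).

We compute $\lambda$ over $\CC$, at a point $u_1\in Z(\CC)$. Its annihilator
$\fb$ lies in $\fB$. In a flat coordinate we have $u=u_1+\epsilon$ and
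$\alpha u=\alpha u_1+\alpha\epsilon$. So for small $\epsilon$ the marked points
lie in disjoint discs, one for each class $D$ of $\Sigma\cup\{0\}$ modulo
$\fb$. When $\epsilon$ turns around $0$ each disc makes a full turn, and
$\lambda$ is the product of the Dehn twists about their boundaries. Choose
generators $a,b,x_\alpha$ adapted to the discs, so that the boundary of the
disc of $D$ is a product $x_D$ of the $x_\alpha$ with $\alpha\in D\cap\Sigma$.
Let $D_0$ be the class of $0$; its disc contains the base point. Then
$\lambda$ is the automorphism
\begin{equation}
\label{twist}
a\mapsto a,\qquad b\mapsto b,\qquad
x_\alpha\mapsto x_Dx_\alpha x_D^{-1}\quad(\alpha\in D),
\end{equation}
followed by conjugation by $x_{D_0}^{-1}$. As $\deg x_D\geq2$, it has level
$\geq2$.

For $\gamma$ of level $\geq2$ the operator $\gamma-1$ induces a derivation of
degree $2$ of $\gr A$. This derivation is additive in $\gamma$, and it
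vanishes exactly when $\gamma$ has level $\geq3$. Put
$\xi_D=\sum_{\alpha\in D\cap\Sigma}\xi_\alpha$. The derivation attached to
$\lambda$ is the sum of $[\xi_{D_0},\cdot\,]$ and the derivation that kills
$\gr_1A$ and sends $\xi_\alpha$ to $[\xi_D,\xi_\alpha]$ for $\alpha\in D$.
Since $\gr_1A$ and the $\xi_\alpha$ generate $\gr A$, it depends only on $\fb$.

For each $\fb$ let $\lambda_\fb$ be one of the $\lambda$'s with annihilator
$\fb$. Replace each of the others by $\lambda\lambda_\fb^{-1}$, which has level
$\geq3$. The image of $\Gal(\ov F/F)$ acting on the torsion of $E$ is open in
$\widehat R^\times$ \cite[Sect.~4.5]{Se}. So the number of closed points with a
given annihilator is bounded. This gives b) and c).

Finally suppose $\fb\cap\Sigma=\emptyset$, so that $x_{D_0}=1$. By (\ref{twist})
the element $\lambda_\fb$ acts trivially once $x_D$ commutes with $x_\alpha$ for
all $\alpha\in D$. In each class one of these relations follows from the others,
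and $\#D-1\leq\binom{\#D}{2}$. The commutators have degree $\geq4$.
\end{pf}

The group $Q$ has $2k\sim2L^2$ generators, and there are also about $2L^2$
elements $\lambda_\fb$. Golod's method needs the first number to exceed the
second. We gain the necessary margin from the ideals generated near the corners
of $2H$, for which $m(\fb)$ is small.

\medskip
\noindent{\it Proof of Theorem \ref{group}:}\/
Put $\rho=2e^{-15}$. Let $\fB_0$ be the set of ideals generated by the elements
$$
\beta=2L-x\zeta-y\bar\zeta,\qquad x,y\in\ZZ,\quad
1\leq x,y\leq L/2,\quad xy\leq\rho L^2/8 .
$$
Each $\beta$ is the sum of the points $L-x\zeta$ and $L-y\bar\zeta$ of $H$, so
$\fB_0\subseteq\fB$. We have $|\beta|\geq3L/2$ and $|\arg\beta|<\pi/6$. Hence
these ideals are distinct and do not meet $\Sigma$. As $L\to\infty$,
\begin{equation}
\label{rare}
\#\fB_0\sim\frac{\rho L^2}{8}\Bigl(1+\log\frac2\rho\Bigr)=2\rho L^2 .
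\end{equation}

Since $\sqrt3\,|\beta|>2L$, two distinct elements of $\Sigma$ which are
congruent modulo $\beta$ differ by a unit times $\beta$. Suppose
$\alpha-\alpha'=\beta$. Measuring from the vertices $\pm L$ of $H$ we can write
$\alpha=L-x_1\zeta-y_1\bar\zeta$ and $\alpha'=-L+x_2\zeta+y_2\bar\zeta$ with
positive integers $x_i,y_i$. Then $x_1+x_2=x$ and $y_1+y_2=y$, which leaves at
most $xy$ possibilities. There are six units, so $m(\beta R)\leq3xy$ and
\begin{equation}
\label{pairs}
\sum_{\fb\in\fB_0}m(\fb)\leq\frac{3\rho L^2}{8}\,\#\fB_0
\sim\frac{3\rho^2}{16}\,(2L^2)^2 .
\end{equation}

Put $\theta=(1-\rho/2)^{-1}$, $\tau=\theta/(2L^2)$, and $t=\sqrt\tau$. Let $\Phi$
be the free pro-$2$ group on the $\lambda_\fb$ with $\fb\notin\fB_0$, which
get weight $2$, and the generators in c), which get weight $3$. It acts on
$G$ through $\Gamma$. Let $\sigma$ be the sum of $t^{\rm weight}$ over its
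generators. By (\ref{rare}), as $L\to\infty$,
\begin{equation}
\label{limits}
\sigma\to(1-\rho)\theta=1-\frac{\rho\theta}{2},\qquad
2k\tau\to\theta=1+\frac{\rho\theta}{2} .
\end{equation}

Let $S_0$ consist of the elements of degree $\geq4$ which Proposition
\ref{monodromy} attaches to the ideals in $\fB_0$, together with the elements
$\gamma(g)g^{-1}$ for $\gamma$ in a) and $g\in\{a,b,x_\alpha\}$. By
(\ref{raise}) and (\ref{pairs}),
$$
\sum_{r\in S_0}t^{\deg r}\leq t^4\sum_{\fb\in\fB_0}m(\fb)+c\,(2t^2+3kt^3)
\leq\frac{3\rho^2\theta^2}{16}+o(1).
$$
Let $S_1$ be the smallest set containing $S_0$ and stable under the operations
$r\mapsto\phi(r)r^{-1}$, where $\phi$ runs through the generators of $\Phi$. By
(\ref{raise}) and (\ref{limits}),
$$
\sum_{r\in S_1}t^{\deg r}\leq\frac1{1-\sigma}\sum_{r\in S_0}t^{\deg r}
\leq\frac{3\rho\theta}{8}+o(1).
$$
Since $3/8<1/2$, we can fix $L$ so large that $\sigma<1$ and
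\begin{equation}
\label{margin}
1-2k\tau+3k\tau^2+\sum_{r\in S_1}t^{\deg r}<0 .
\end{equation}
The normal closure $G_1$ of $S_1$ in $G$ is stable under $\Phi$, and the
remaining generators of $\Gamma$ act trivially modulo $G_1$. So $\Gamma$ acts on
$G/G_1$, and $\Gamma$ and $\Phi$ have the same image $\ov\Gamma$ in
$\Aut(G/G_1)$.

We now make this action finite. The algebra $\FF[[\Phi]]$ is a ring of
noncommutative power series in weighted variables. If $e_j$ is the number of
monomials of weight $j$, then $\sum e_jt^j=(1-\sigma)^{-1}<\infty$. Let $\Phi_j$
be the open normal subgroup of those $\phi$ for which $\phi-1$ involves only
monomials of weight at least $j$. Its elements act with level $\geq j$, and
$\dim\Phi_j/\Phi_{j+1}\leq e_j$. Thus $\Phi_h$ is generated by a set containing
at most $e_j$ elements chosen from $\Phi_j$ for each $j\geq h$. Let $S_2$
consist of the $\phi(g)g^{-1}$ with $\phi$ in this set and
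$g\in\{a,b,x_\alpha\}$. Then
$$
\sum_{r\in S_2}t^{\deg r}\leq(3k+2)\sum_{j\geq h}e_jt^j .
$$
So for large $h$ the inequality (\ref{margin}) remains true with $S_1\cup S_2$
in place of $S_1$.

Let $\Pi$ be the quotient of $Q$ by the normal closure of the image of
$S_1\cup S_2$. The group $Q$ has a presentation with $2k$ generators and $3k$
relators of depth $2$. By (\ref{compare}) the image in $Q$ of an element of
degree $\geq j$ lifts to an element of depth $\geq j/2$ in the free group.
Hence $\Pi$ satisfies (\ref{gs}). The rest of (1), and (2), follow from
Proposition \ref{two}.

For (3) let $\Gal(\ov M/M')$ be the preimage in $\Gal(\ov M/M)$ of the image of
$\Phi_h$ in $\ov\Gamma$. It is open, and $G\to\Pi$ is invariant under it by the
choice of $S_2$. The generators of $\Phi$ come from $\Gal(\ov M/M\ov F)$, so
this group maps onto $\ov\Gamma$. Therefore $F$ is algebraically closed in $M'$.
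\qed

\section{Proof of Theorem \ref{main}}

We first need a lower bound for the number of subgroups of $\Pi$. A bound of
this kind for Golod-Shafarevich groups is due to Jaikin-Zapirain, in an
appendix to \cite{Er}. We include a proof of the form we use.

\begin{lemma}
\label{growth}
A Golod-Shafarevich pro-$2$ group $\Pi$ is infinite. Moreover there is
$\kappa>0$ such that
$$
\dim H^1(U,\FF)\geq\exp\bigl((\log[\Pi:U])^\kappa\bigr)
$$
for arbitrarily small open normal subgroups $U$ of $\Pi$.
\end{lemma}

\begin{pf}
Write $-\delta(\tau)$ for the left side of (\ref{gs}). Let $U$ be an open normal
subgroup, let $B=\FF[\Pi/U]$, and let $J$ be its augmentation ideal. Put
$b_i=\dim B/J^i$, with $b_i=0$ for $i\leq0$. There is an exact sequence
$$
0\to H_1(U,\FF)\to W\to J\to0 ,
$$
where $W$ is the quotient of $B^d$ by the vectors of Fox derivatives of the
relators. The vector of $r$ has entries in $J^{\omega(r)-1}$. Computing
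dimensions in $W/J^{i-1}W$ we get, for $i\geq1$,
\begin{equation}
\label{fox}
\dim H_1(U,\FF)\geq d\,b_{i-1}-\sum_rb_{i-\omega(r)}-b_i+1 .
\end{equation}
Multiplying by $\tau^i$ and summing gives
\begin{equation}
\label{rank}
\dim H_1(U,\FF)\geq\delta(\tau)\sum_{i\geq0}\tau^i\dim J^i/J^{i+1}.
\end{equation}
In particular $U\neq1$, so $\Pi$ is infinite.

Let $\Pi_i$ be the Zassenhaus filtration and put
$c_i=\dim\Pi_i/\Pi_{i+1}\leq d^i$. For $U=\Pi_{m+1}$ the sum in (\ref{rank}) is
$\prod_{i\leq m}(1+\tau^i)^{c_i}$ by Jennings' theorem; see \cite[Ch.~7]{Ko}.
Choose $\tau'<\tau$ with $\delta(\tau')>0$. The inequality (\ref{fox}) also holds
for $U=1$ and $B=\FF[[\Pi]]$, with left side $0$. Summing it as before shows
that $\sum b_i\tau'^{\,i}$ cannot converge in that case. Hence
$\prod_i(1+\tau'^{\,i})^{c_i}$ diverges, and $c_m\geq\tau'^{\,-m}/m^2$ for
infinitely many $m$. For these $m$ and $U=\Pi_{m+1}$ we obtain
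$$
\log\dim H_1(U,\FF)\geq\frac{(\tau/\tau')^m}{2m^2}+\log\delta(\tau),\qquad
\log[\Pi:U]\leq d^{m+1}.
$$
So any positive $\kappa<\log(\tau/\tau')/\log d$ will do.
\end{pf}

The next lemma is standard; compare \cite[Sect.~5]{Ch}.

\begin{lemma}
\label{extend}
Let $\cY$ be a smooth proper curve of genus at least $2$ over a discrete
valuation ring of characteristic $0$, with generic fiber $Y$. Let $Y'\to Y$ be
a geometrically connected \'etale Galois cover of $2$-power degree in which some
rational point splits completely. Suppose that the residue characteristic is not
$2$, or that $Y'$ has potentially good reduction. Then $Y'$ extends to a finite
\'etale cover of $\cY$.
\end{lemma}

\begin{pf}
We may assume that the ring is complete and strictly henselian. We claim that
the cover extends after a finite extension of the ring. If the residue
characteristic is not $2$, this is Grothendieck's specialization theorem
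\cite[Exp.~X]{SGA}. Otherwise pass to an extension over which $Y'$ has a smooth
model $\cY'$. The Galois group acts on $\cY'$, and it acts faithfully on the
special fiber by \cite[Theorem 1.11]{DM}. The quotient is a smooth model of $Y$,
so it is $\cY$. Thus $\cY'\to\cY$ is \'etale in codimension $1$, and it is \'etale
by purity.

It follows that geometrically $Y'$ is the lift of an \'etale cover of the special
fiber of $\cY$. That cover also lifts over the original ring, and every section
of $\cY$ splits in the lift. The generic fiber of the lift and $Y'$ are pointed
covers of $Y$ which become isomorphic over an algebraic closure. A pointed
isomorphism of connected covers is unique, so it descends.
\end{pf}

Now take $\Pi$, $w$, and $M'$ as in Theorem \ref{group}. By (3) the map
$G\to\Pi$ extends to the fundamental group of $E_{M'}\setminus\Sigma u$ so as to
be trivial on the section given by $O$. Each open normal subgroup $U\subseteq\Pi$
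therefore defines a smooth projective geometrically connected curve $Y_U/M'$. It
is a Galois cover of $E$ in which $O$ splits completely. By (1) we can fix an
open normal subgroup $U_0$ containing no nontrivial image of an inertia element.
Put $Y=Y_{U_0}$. Then $Y\to E$ is ramified, so $Y$ has genus at least $2$, and
$Y_U\to Y$ is \'etale for $U\subseteq U_0$.

\begin{proposition}
\label{family}
There are a number field $F'$ and a regular integral quasi-projective scheme
$\cU$ over $\cO_{F'}$, whose function field is a finite extension of $M'$, such
that\\
{\rm 1.}\hspace*{1em}$\cU\to\Spec\cO_{F'}$ is surjective with geometrically
irreducible generic fiber;\\
{\rm 2.}\hspace*{1em}$Y$ extends to a smooth proper curve $\cY\to\cU$;\\
{\rm 3.}\hspace*{1em}every $Y_U$ with $U\subseteq U_0$ extends to a finite
\'etale cover $\cY_U\to\cY$, with geometrically connected fibers over $\cU$.
\end{proposition}

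\begin{pf}
For each prime $\fp$ of $F$ we choose a discrete valuation $w_\fp$ of $M'$
above $\fp$, with residue field transcendental over $R/\fp$, at which $Y$ has
potentially good reduction. For the unique prime above $2$ take the restriction
of $w$. For any other $\fp$ take a valuation coming from the generic point of
the special fiber of a smooth model of $E$ over an extension of $F$. There $u$
reduces to a nontorsion point, so the branch points stay distinct. The tame
cover $Y$ then has potentially good reduction \cite[Exp.~XIII]{SGA}.

Let $M''/M'$ be the Galois extension generated by the $15$-torsion of the
jacobian of $Y$. Over $M''$ the curve $Y$ has stable reduction at every discrete
valuation, so it has good reduction at the valuations above the $w_\fp$. Let $F'$
be the algebraic closure of $F$ in $M''$. Since $F$ is algebraically closed in
$M'$, the extension $F'/F$ is Galois and $\Gal(M''/M')$ maps onto $\Gal(F'/F)$.
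Hence for every prime $\fq$ of $F'$ above $\fp$ there is a valuation $w_\fq$ of
$M''$ above both $\fq$ and $w_\fp$.

The curve $Y$ extends to a smooth proper curve over some model of $M''$ over
$\cO_{F'}$, and this model has nonempty fibers outside a finite set $S$ of
primes. Include the primes above $2$ in $S$. The $w_\fq$ are divisorial, so
there is a normal projective model of $M''$ on which each $w_\fq$ with
$\fq\in S$ is given by a component of the fiber above $\fq$. We may take it to
agree with a normal projective completion of the first model outside $S$.
Remove the singular points and all other components of the fibers above $S$. Let
$\cU$ be the largest open subset of what remains over which $Y$ extends to a
smooth proper curve. It exists because such extensions over a normal base are
unique \cite[Theorem 1.11]{DM}, and so they glue. Statements (1) and (2) are now
clear.

At the points of codimension $1$ of $\cU$ with residue characteristic $2$, every
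$Y_U$ has potentially good reduction by Theorem \ref{group}(2). So Lemma
\ref{extend} applies at all points of codimension $1$. As $\cY$ is regular,
purity shows that its normalization $\cY_U$ in $Y_U$ is finite \'etale over it.
The morphism $\cY_U\to\cU$ is smooth and proper with geometrically connected
generic fiber, so all its fibers are geometrically connected.
\end{pf}

Rumely's theorem, in the form given by Moret-Bailly (\cite{Ru},
\cite[Th\'eor\`eme 1.7]{MB}), says the following. An irreducible separated scheme
of finite type over a ring of integers, which is surjective over that ring and
has geometrically irreducible generic fiber, has a point over the ring of
integers of some finite extension. Hence $\cU(\cO_K)\neq\emptyset$ for some
number field $K$. Let $\cC/\cO_K$ be the pullback of $\cY$ by such a point, and
let $g_0\geq2$ be its genus. By Proposition \ref{family} we have a homomorphism
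$\pi_1(\cC)\to U_0$ which is already surjective on $\pi_1(\cC_{\ov K})$. So every
open subgroup $V\subseteq U_0$ gives a finite \'etale cover $\cC_V\to\cC$. It is
a smooth proper curve over $\cO_K$ with geometrically connected fibers of genus
$1+[U_0:V](g_0-1)$.

Take $U\subseteq U_0$ as in Lemma \ref{growth} and put $h=\dim H^1(U,\FF)$. The
$2^h-1$ subgroups $V$ of index $2$ in $U$ give double covers $\cC_V\to\cC_U$
which are distinct over $\ov K$. They all have genus $g=1+2[U_0:U](g_0-1)$. To
exhibit a given curve over $\ov K$ as a double cover of $\cC_U$, one must choose
an involution and an isomorphism of the quotient with $\cC_U$. By Hurwitz's bound
this can be done in at most $(84g)^2$ ways. So the $\cC_V$ fall into at least
$(2^h-1)/(84g)^2$ classes over $\ov K$. Since $\log g=\log[\Pi:U]+O(1)$, this
gives the lower bound of Theorem \ref{main} after decreasing $\kappa$.

It remains to bound the Faltings height. In what follows $C_1,C_2,\ldots$ are
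positive constants independent of $V$. Embed $\cC$ in a projective space over
$\cO_K$ and give $\mathcal L=\cO(1)$ the Fubini-Study metric. Its curvature
$\mu$ is a volume form on $\cC(\CC)$, the union of the complex curves at all
embeddings of $K$. Metrize the relative canonical bundle $\Omega^1$ by
$\|s\|^2\mu=\frac i2\,s\wedge\bar s$. Pull these data back to $\cC_V$, and put
$n=[U_0:V]$. Since the cover is \'etale, $\Omega^1$ pulls back to the canonical
bundle. For a nonzero element $s$ of $\Lambda=H^0(\cC_V,\Omega^1)$, arithmetic
intersection theory gives
$$
n\,(\ov{\Omega}{}^1\cdot\ov{\mathcal L})_{\cC}
=h_{\mathcal L}(\operatorname{div}s)-\int_{\cC_V(\CC)}\log\|s\|\,\mu ,
$$
and the height of an effective cycle is nonnegative \cite[Sect.~3.2]{BGS}. So the
integral is at least $-C_1n$. The total mass of $\mu$ is $C_2n$, and Jensen's
inequality yields
$$
\int_{\cC_V(\CC)}\tfrac i2\,s\wedge\bar s\geq C_3\,n .
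$$
Thus $\Lambda$ is a Euclidean lattice of rank $g[K:\QQ]\leq C_4n$ with no nonzero
vector shorter than $\sqrt{C_3n}$. By Minkowski's theorem its covolume is at least
$e^{-C_5g}$. On the other hand, by the definition of the Faltings height, the
logarithm of this covolume is $-[K:\QQ]\,h_{\rm Fal}(\cC_V)+O_K(g)$. Hence
$h_{\rm Fal}(\cC_V)\leq Cg$, and Theorem \ref{main} is proved.

\begin{thebibliography}{HMR}

\bibitem[Ab]{Ab} V.~A. Abrashkin, {\em Galois modules of group schemes of period
$p$ over the ring of Witt vectors}, Math. USSR-Izv. {\bf 31} (1988), 1--46.

\bibitem[BGS]{BGS} J.-B. Bost, H.~Gillet, and C.~Soul\'e, {\em Heights of
projective varieties and positive Green forms}, J. Amer. Math. Soc. {\bf 7}
(1994), 903--1027.

\bibitem[Ch]{Ch} P.~Chenal, {\em A proper arithmetic surface with an infinite
\'etale fundamental group}, arXiv:2610.05972.

\bibitem[Cr]{Cr} R.~Crew, {\em \'Etale $p$-covers in characteristic $p$},
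Compositio Math. {\bf 52} (1984), 31--45.

\bibitem[DM]{DM} P.~Deligne and D.~Mumford, {\em The irreducibility of the space
of curves of given genus}, Publ. Math. IH\'ES {\bf 36} (1969), 75--109.

\bibitem[Er]{Er} M.~Ershov, {\em Kazhdan quotients of Golod-Shafarevich groups},
with appendices by A.~Jaikin-Zapirain, Proc. London Math. Soc. {\bf 102} (2011),
599--636.

\bibitem[Fa]{Fa} G.~Faltings, {\em Endlichkeitss\"atze f\"ur abelsche
Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. {\bf 73} (1983), 349--366.

\bibitem[Fo]{Fo} J.-M. Fontaine, {\em Il n'y a pas de vari\'et\'e ab\'elienne sur
$\ZZ$}, Invent. Math. {\bf 81} (1985), 515--538.

\bibitem[Go]{Go} E.~S. Golod, {\em On nil-algebras and finitely approximable
$p$-groups}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 28} (1964), 273--276.

\bibitem[HMR]{HMR} F.~Hajir, C.~Maire, and R.~Ramakrishna, {\em Cutting towers of
number fields}, Ann. Math. Qu\'ebec {\bf 45} (2021), 321--345.

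\bibitem[KM]{KM} N.~Katz and B.~Mazur, {\em Arithmetic Moduli of Elliptic Curves},
Ann. of Math. Studies {\bf 108}, Princeton, 1985.

\bibitem[KP]{KP} T.~Keller and C.~Pagano, {\em Golod--Shafarevich for arithmetic
surfaces}, arXiv:2610.06461.

\bibitem[Ko]{Ko} H.~Koch, {\em Galois Theory of $p$-Extensions}, Springer, 2002.

\bibitem[MB]{MB} L.~Moret-Bailly, {\em Groupes de Picard et probl\`emes de Skolem
I}, Ann. Sci. \'Ecole Norm. Sup. {\bf 22} (1989), 161--179.

\bibitem[Pa]{Pa} G.~Pagot, {\em Rel\`evement en caract\'eristique z\'ero d'actions
de groupes ab\'eliens de type $(p,\ldots,p)$}, thesis, Bordeaux, 2002.

\bibitem[Ru]{Ru} R.~Rumely, {\em Arithmetic over the ring of all algebraic
integers}, J. reine angew. Math. {\bf 368} (1986), 127--133.

\bibitem[Se]{Se} J.-P. Serre, {\em Propri\'et\'es galoisiennes des points d'ordre
fini des courbes elliptiques}, Invent. Math. {\bf 15} (1972), 259--331.

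\bibitem[SGA]{SGA} A.~Grothendieck, {\em Rev\^etements \'etales et groupe
fondamental (SGA 1)}, Lecture Notes in Math. {\bf 224}, Springer, 1971.

\end{thebibliography}
\end{document}
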